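\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,bm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}{Construction}

\DeclareMathOperator{\ir}{Irr}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\ba}{{\bm a}}
\newcommand{\bb}{{\bm b}}
\newcommand{\bc}{{\bm c}}
\newcommand{\br}{{\bm r}}
\newcommand{\bs}{{\bm s}}
\newcommand{\bu}{{\bm u}}
\newcommand{\bv}{{\bm v}}
\newcommand{\bw}{{\bm w}}
\newcommand{\bx}{{\bm x}}
\newcommand{\by}{{\bm y}}
\newcommand{\bz}{{\bm z}}

\begin{document}

\title{Codes for correcting short duplications and multiple edits, with optimal redundancy for two edits}
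\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Data stored in DNA is exposed to tandem duplications as well as to edits, that is, insertions, deletions, and substitutions. This paper considers codes of length $n$ that correct any number of duplications of length at most $3$ together with at most $p$ edits, where $p$ and the alphabet size $q\ge4$ are constants. Known constructions use about $8p\log_q n$ more redundant symbols than codes for duplications only, and the known existence bound is $2p\log_q n$. Even without duplications, the best known coefficient of $\log_q n$ is $2p-1$. We show that $p\log_q n-O(1)$ extra symbols are necessary, that $(p+o(1))\log_q n$ suffice for $p\le2$, and that $(2p-1-1/(2p)!)\log_q n$ suffice for $p\ge3$. The upper bounds also hold for edits alone, over every alphabet. In particular, the optimal redundancy of binary two-deletion codes is $(2+o(1))\log_2 n$. The results concern existence, and no efficient encoder is given.
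\end{abstract}

\section{Introduction}

DNA is an attractive medium for archival storage because it is dense and durable~\cite{yazdi}. Its errors, however, are more varied than those of conventional media. A stored string may suffer \emph{edits} (insertions, deletions, and substitutions) and, particularly in a living organism, duplications~\cite{jain}. This paper asks how much redundancy is needed to correct both.

A \emph{(tandem) duplication} replaces a substring $\bv$ by $\bv\bv$, as in $\mathsf{GATC}\to\mathsf{GAT\underline{AT}C}$. It is \emph{short} if $\bv$ has length at most $3$. Jain et al.~\cite{jain} showed that the \emph{irreducible} strings, which contain no such $\bv\bv$, form a code correcting any number of short duplications. Kova\v{c}evi\'c~\cite{kovacevic} proved that this code has optimal asymptotic rate. We therefore measure a code for duplications and edits by its \emph{extra redundancy} over the irreducible strings of the same length.

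Tang and Farnoud~\cite{tf} constructed codes for short duplications and one edit. The work closest to this paper is that of Tang, Wang, Lou, Gabrys, and Farnoud~\cite{twlgf}. For $p$ edits and alphabet size $q\ge4$, they gave polynomial-time codes with extra redundancy $8p(\log_q n)(1+o(1))$. They also obtained the coefficient $4p$ with an error-free side channel, and a Gilbert--Varshamov bound with coefficient $2p$.

For $p$ edits without duplications, the classical bounds place the coefficient of $\log_q n$ between $p$ and $2p$~\cite{levenshtein}. The value $2p$ was recently reached by polynomial-time codes~\cite{bui,gsy,xie}. En Gad~\cite{engad} proved that codes with coefficient $2p-1$ exist, also when each edit replaces a substring of bounded length. To our knowledge this is the best bound for every $p\ge2$, even for binary codes that correct deletions only. One substring edit can be corrected with coefficient $1$~\cite{li}. More is known for substitutions alone. Over an arbitrary alphabet, Yekhanin and Dumer~\cite{yd} achieved $2p-2+1/(2p-1)$, and Yekhanin~\cite{yekhanin} achieved $2p-2$ for $p\ge2$, which is optimal for $p=2$.

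We prove that there are codes for short duplications and $p$ edits with extra redundancy at most
\begin{equation}\label{eq:main}
\rho_p(n)=\begin{cases}
\log_q n+O(\log\log n), & p=1,\\
2\log_q n+O\big((\log n)^{3/4}\big), & p=2,\\
\big(2p-1-\frac1{(2p)!}\big)\log_q n, & p\ge3
\end{cases}
\end{equation}
(Theorem~\ref{thm:main}). We also prove that every such code, whether or not its codewords are irreducible, has extra redundancy at least $p\log_q n-O(1)$ (Theorem~\ref{thm:lower}). This determines the leading term for $p\le2$. The bound~\eqref{eq:main} also holds for channels without duplications (Theorem~\ref{thm:edits}), where it improves on~\cite{engad} for every $p\ge2$ and settles the leading term for two deletions and for two edits. The natural goal is the coefficient $p$ for all $p$, and we do not reach it: for $p\ge3$ the gain over $2p-1$ is small. Also, unlike the codes of~\cite{twlgf}, ours do not come with polynomial-time algorithms.

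The first challenge is that algebraic parity checks refer to positions, which insertions and deletions shift. Synchronization strings~\cite{hs} restore positions, but their redundancy is linear in $n$. Instead, we assign to each codeword a \emph{reference string} that resembles it, in such a way that confusable codewords receive the same reference. This costs only $O(\log\log n)$ symbols. The assignment uses exponential clocks, as in low-diameter graph decompositions~\cite{mpx}, with the weights of the exponential mechanism~\cite{mt}. As in~\cite{engad}, we work with strings whose long substrings are distinct. The reference then cuts the codeword into numbered blocks, and an edit alters at most two adjacent blocks.

The second challenge is that two adjacent blocks must be corrected for the price of one, so codes for the Hamming metric cannot be used directly. For $p=2$, we combine first and second moments with Behrend's sphere argument~\cite{behrend}. Related combinations appear in~\cite{ruzsa,yekhanin}. To handle adjacent errors, we give the checks polynomial coefficients, whose signs can be chosen by choosing a real evaluation point. For $p\ge3$, we join long blocks using the codes of~\cite{yd} and protect their boundaries greedily.

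Section~\ref{sec:prelim} gives the notation and preliminaries. Section~\ref{sec:reduction} reduces edits to bursts of substitutions. Section~\ref{sec:codes} presents the codes and their redundancy, assuming auxiliary labeling functions that are constructed in Section~\ref{sec:aux}. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:conclusion} concludes the paper.

\section{Notation and Preliminaries}\label{sec:prelim}

Let $\Sigma_q=\{0,\dots,q-1\}$ and $[b]=\{1,\dots,b\}$. Strings are written in bold, $|\bx|$ is the length of $\bx$, and $\|S\|$ is the size of a set $S$. Logarithms are to the base $2$ unless a base is shown. Throughout, $n$ is sufficiently large, and implied constants may depend on the parameters declared constant.

From now on, duplications are short. A \emph{repeat} is a substring $\bv\bv$ with $1\le|\bv|\le3$, and a \emph{deduplication} replaces it by $\bv$. The set of strings in $\Sigma_q^n$ without repeats is $\ir_q(n)$. A \emph{descendant} of $\bx$ is a string obtained from $\bx$ by zero or more duplications. Each string $\bx$ is a descendant of exactly one irreducible string, its \emph{root} $R(\bx)$~\cite{jain}.

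A code $\cC\subseteq\Sigma_q^n$ \emph{corrects duplications and $p$ edits} if no string can be obtained from two distinct codewords by any number of duplications and at most $p$ edits, in any order. Its \emph{redundancy} is $n-\log_q\|\cC\|$, and its \emph{extra redundancy} is $\log_q(\|\ir_q(n)\|/\|\cC\|)$. The baseline used in~\cite{twlgf} differs from this one by $O(1)$.

The edit distance $d(\bx,\by)$ is the least number of edits that transform $\bx$ into $\by$. Equivalently, it is the least number of non-matching columns in an \emph{alignment} of the two strings, whose columns are matches, substitutions, insertions, and deletions. An \emph{$\cL$-substring edit} replaces a substring of length at most $\cL$ by a string of length at most $\cL$. Either may be empty.

\begin{theorem}[{\cite[Theorem~5]{tf}, \cite[Theorem~12 and Section~IV-B]{twlgf}}]\label{thm:root}
If $\bv$ is obtained from $\bx$ by duplications and at most $p$ edits, then $R(\bv)$ can be obtained from $R(\bx)$ by at most $p$ $17$-substring edits.
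\end{theorem}

The cited theorems are stated for substitutions. As observed there, they extend to edits, because an insertion is a duplication followed by a substitution, and a deletion is a substitution followed by a deduplication.

Let $L=\lceil\log^2 n\rceil$. A string of length $n$ is \emph{$L$-unique} if no string of length $L$ occurs in it at two different positions. The next lemma is proved in Appendix~\ref{app:unique}.

\begin{lemma}\label{lem:unique}
For $q\ge4$ and all $j\ge0$, we have $2\|\ir_q(j)\|\le\|\ir_q(j+1)\|\le q\|\ir_q(j)\|$, and at least half of the strings in $\ir_q(n)$ are $L$-unique. For $q\ge2$, at least half of the strings in $\Sigma_q^n$ are $L$-unique.
\end{lemma}

\begin{definition}
A \emph{burst} is a pair $\{i,i+1\}$ of adjacent positions. Two strings $\bs,\bs'\in[Q]^n$ \emph{differ in $W$ bursts} if $\bs\ne\bs'$ and the positions where they differ are covered by at most $W$ bursts. A function $f$ on $[Q]^n$ is a \emph{$W$-burst labeling function} if $f(\bs)\ne f(\bs')$ for all such $\bs,\bs'$.
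\end{definition}

\section{From substring edits to bursts of substitutions}\label{sec:reduction}

In this section $q\ge2$, $W$, and $\cL$ are constants, and $D=W\cL$. We call distinct strings $\bx,\by\in\Sigma_q^n$ \emph{close} if one can be obtained from the other by at most $W$ $\cL$-substring edits. In that case $d(\bx,\by)\le D$. Moreover, by following the symbols that are never removed, we can write
\begin{equation}\label{eq:sites}
\bx=\bu_0\ba_1\bu_1\cdots\ba_w\bu_w,\qquad \by=\bu_0\bb_1\bu_1\cdots\bb_w\bu_w,
\end{equation}
where $w\le W$ and $|\ba_i|,|\bb_i|\le D$. Our goal is the following theorem.

\begin{theorem}\label{thm:reduction}
Let $S\subseteq\Sigma_q^n$ be a set of $L$-unique strings. There exist $Q\le(\log n)^{O(1)}$, a subset $S'\subseteq S$ with $\|S'\|\ge\|S\|/(\log n)^{O(1)}$, and a map $\varphi:S'\to[Q]^n$ such that $\varphi(\bx)$ and $\varphi(\by)$ differ in $W$ bursts whenever $\bx,\by\in S'$ are close.
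\end{theorem}

We use the parameters
\[
k=\lceil3\log n\rceil,\quad h=(2k+1)(L+1),\quad \zeta=(2k+1)h,\quad \ell=\lceil\log^5 n\rceil,\quad \epsilon=\frac1{2(2\ell+1)(2q+1)}.
\]
Note that $\zeta=o(\ell)$. To \emph{split} a string is to cut it into pieces of length $\ell$, except that the last piece has length in $[\ell,2\ell)$.

\subsection{Reference strings}

\begin{definition}
Split $\bx\in\Sigma_q^n$ as $\bx_1\cdots\bx_M$. A string $\bc\in\Sigma_q^*$ is a \emph{reference} for $\bx$ if it can be written as $\bc_1\cdots\bc_M$ with $d(\bx_i,\bc_i)<k$ for all $i$.
\end{definition}

Give every $\bc\in\Sigma_q^*$ the weight $\omega_\bx(\bc)=\epsilon^{d(\bx,\bc)}$, and let $Z_\bx$ be the total weight.

\begin{lemma}\label{lem:weight}
The sum $Z_\bx$ is finite, and the references for $\bx$ have total weight at least $Z_\bx/2$.
\end{lemma}

\begin{IEEEproof}
A string at distance $j$ from $\bx_i$ is described by a left-to-right list of $j$ edits. Each has at most $2\ell+1$ possible locations in $\bx_i$ and is one of $2q+1$ operations. So there are at most $(2\epsilon)^{-j}$ such strings. Furthermore, $d(\bx,\bc)$ is the minimum of $\sum_i d(\bx_i,\bc_i)$ over all factorizations $\bc=\bc_1\cdots\bc_M$. Hence $Z_\bx\le(\sum_{j\ge0}2^{-j})^M<\infty$.

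Suppose $\bc$ is not a reference. Fix a minimizing factorization, and let $i$ be the first index with $j:=d(\bx_i,\bc_i)\ge k$. Replacing $\bc_i$ by $\bx_i$ gives a string $\bc'$ with $\omega_\bx(\bc)\le\epsilon^j\omega_\bx(\bc')$. We can recover $\bc$ from $\bc'$, the index $i$, the length $|\bc_1\cdots\bc_{i-1}|<2n$, and $\bc_i$. Therefore the strings that are not references have total weight at most $2n^2\sum_{j\ge k}2^{-j}Z_\bx\le4Z_\bx/n$.
\end{IEEEproof}

\begin{lemma}\label{lem:common}
For every $S\subseteq\Sigma_q^n$, there are a subset $S'$ with $\|S'\|\ge\epsilon^D\|S\|/2$ and a reference $\bc(\bx)$ for each $\bx\in S'$ such that $\bc(\bx)=\bc(\by)$ whenever $\bx,\by\in S'$ are close.
\end{lemma}

\begin{IEEEproof}
Let $K=\epsilon^{-D}$, and let $E_\bc$, $\bc\in\Sigma_q^*$, be independent exponential random variables with mean $1$. We say that $\bc$ \emph{captures} $\bx$ if
\[
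\frac{E_{\bc'}}{\omega_\bx(\bc')}>K\frac{E_\bc}{\omega_\bx(\bc)}\qquad\text{for all }\bc'\ne\bc.
\]
At most one string captures $\bx$. With $\omega=\omega_\bx(\bc)$, the probability that $\bc$ does so is
\[
\int_0^\infty\omega e^{-\omega t}e^{-K(Z_\bx-\omega)t}\,dt=\frac{\omega}{\omega+K(Z_\bx-\omega)}\ge\frac{\omega}{KZ_\bx}.
\]
By Lemma~\ref{lem:weight}, $\bx$ is captured by one of its references with probability at least $1/(2K)$. Fix an outcome in which this happens for at least $\|S\|/(2K)$ strings of $S$. Let $S'$ consist of these strings, and let $\bc(\bx)$ be the string that captures $\bx$.

Suppose that close strings $\bx$ and $\by$ are captured by $\bc$ and $\bc'\ne\bc$, respectively. Multiplying the two defining inequalities gives
\[
\frac{\omega_\bx(\bc)}{\omega_\by(\bc)}\cdot\frac{\omega_\by(\bc')}{\omega_\bx(\bc')}>K^2.
\]
But $d(\bx,\by)\le D$, so by the triangle inequality each factor is at most $K$, a contradiction.
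\end{IEEEproof}

\subsection{Cutting a string into blocks}

Let $\bc$ be a reference for an $L$-unique string $\bx$, so that $n/2\le|\bc|\le2n$. Split $\bc$ as $C_1\cdots C_m$. For $j\ge2$, cut the first $\zeta$ symbols of $C_j$ into $2k+1$ \emph{markers} of length $h$. The markers depend only on $\bc$, and each occurs in $\bx$ at most once because $h\ge L$. Among the markers of $C_j$ that occur in $\bx$, take the one that comes first in $C_j$, and let $\pi_j$ be its starting position in $\bx$. Set $\pi_1=1$ and $\pi_{m+1}=n+1$.

\begin{lemma}\label{lem:markers}
For $2\le j\le m$, some marker of $C_j$ occurs in $\bx$, and any two that occur start within distance $4\zeta$ of each other. Furthermore, $\ell/2\le\pi_{j+1}-\pi_j\le3\ell$ for all $j\in[m]$.
\end{lemma}

\begin{IEEEproof}
Align $\bx$ with $\bc$ by concatenating optimal alignments of $\bx_i$ with $\bc_i$. For $2\le j\le m$, let $\tau_j-1$ be the number of symbols of $\bx$ in the columns that precede the first symbol of $C_j$. Set $\tau_1=1$ and $\tau_{m+1}=n+1$.

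Each $\bc_i$ has length greater than $\ell-k>\zeta$. So the first $\zeta$ symbols of $C_j$ meet at most two of the $\bc_i$, and they span at most $2k$ non-matching columns. Hence one of the $2k+1$ markers spans only matches, and it occurs in $\bx$.

Now take any marker of $C_j$. At least $h-2k$ of its symbols are matched, and the matches form at most $2k+1$ runs of consecutive columns. So one run has length at least $L$. This run is a substring of $\bx$ starting in $[\tau_j,\tau_j+\zeta+2k]$, and by $L$-uniqueness it occurs nowhere else in $\bx$. An occurrence of the marker in $\bx$ contains the run, and so it starts within distance $2\zeta$ of $\tau_j$. This proves the first statement, and shows that $|\pi_j-\tau_j|\le2\zeta$.

Finally, $C_j$ meets $O(1)$ of the $\bc_i$, so $\tau_{j+1}-\tau_j=|C_j|+O(k)$. Hence $\pi_{j+1}-\pi_j=|C_j|+o(\ell)$.
\end{IEEEproof}

The \emph{blocks} of $\bx$ with respect to $\bc$ are the substrings $X_j=x_{\pi_j}\cdots x_{\pi_{j+1}-1}$. Thus $\bx=X_1\cdots X_m$.

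\begin{lemma}\label{lem:local}
Let $\bx$ and $\by$ be close $L$-unique strings with a common reference $\bc$, and let $X_j$ and $Y_j$ be their blocks with respect to $\bc$. The indices $j$ with $X_j\ne Y_j$ are covered by at most $W$ bursts.
\end{lemma}

\begin{IEEEproof}
Use the decomposition~\eqref{eq:sites}. The \emph{site} of $\ba_i$ is the real interval from $|\bu_0\ba_1\cdots\bu_{i-1}|+\frac12$ to $|\bu_0\ba_1\cdots\bu_{i-1}\ba_i|+\frac12$, which has length at most $D$. Let $\pi_j$ and $\pi'_j$ be the cut points of $\bx$ and $\by$, and let $I_j=[\pi_j-5\zeta,\pi_{j+1}+5\zeta]$. The gap between $I_j$ and $I_{j+2}$ is at least $\ell/2-10\zeta>D$. So each site meets at most two of these intervals, with consecutive indices. It suffices to show that $X_j=Y_j$ when $I_j$ meets no site.

In that case the symbols of $\bx$ with positions in $I_j$ belong to a single $\bu_i$. Let $\sigma$ be the shift of $\bu_i$ from $\bx$ to $\by$. We claim that $\pi'_{g}=\pi_{g}+\sigma$ for $g\in\{j,j+1\}$, which gives $X_j=Y_j$.

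If $g=1$ then $i=0$, and if $g=m+1$ then $i=w$. In both cases $\sigma=0$ and the claim holds. Otherwise, the marker at position $\pi_g$ of $\bx$ lies in $\bu_i$, and so it occurs in $\by$ at position $\pi_g+\sigma$. Suppose an earlier marker of $C_g$ occurred in $\by$. By Lemma~\ref{lem:markers} applied to $\by$, it would start within distance $4\zeta$ of that position. It would then lie in $\bu_i$ and occur in $\bx$, contrary to the definition of $\pi_g$. Hence $\pi'_g=\pi_g+\sigma$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:reduction}]
Each string of length at most $3\ell$ is within edit distance $2D$ of at most $(\log n)^{O(1)}$ strings. So we can color these strings greedily with $Q\le(\log n)^{O(1)}$ colors such that two distinct strings have different colors whenever their lengths differ or their distance is at most $2D$. Take $S'$ from Lemma~\ref{lem:common}. Let $\varphi(\bx)$ be the sequence of colors of the blocks of $\bx$ with respect to $\bc(\bx)$, padded with $1$s to length $n$.

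Let $\bx,\by\in S'$ be close. They have the same reference, so by Lemma~\ref{lem:local} it only remains to show that $\varphi(\bx)\ne\varphi(\by)$. Let $j$ be the first index with $X_j\ne Y_j$. If these blocks have different lengths, their colors differ. Otherwise, delete the common prefix $X_1\cdots X_{j-1}$ from $\bx$ and $\by$, which does not change their distance. An optimal alignment of the remaining strings aligns $X_j$, at cost at most $D$, with a prefix of $Y_j\cdots Y_m$ whose length is within $D$ of $|Y_j|$. Thus $d(X_j,Y_j)\le2D$, and again the colors differ.
\end{IEEEproof}

\section{Low-redundancy error-correcting codes}\label{sec:codes}

\subsection{Code construction}

The construction combines Theorem~\ref{thm:reduction} with the following lemma, which is proved in Section~\ref{sec:aux}.

\begin{lemma}\label{lem:label}
Let $p\ge1$ be a constant and $Q\le(\log n)^{O(1)}$. There is a $2p$-burst labeling function on $[Q]^n$ whose number of values is at most
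\begin{enumerate}
\item $n(\log n)^{O(1)}$, if $p=1$;
\item $n^2\,2^{O((\log n)^{3/4})}$, if $p=2$;
\item $n^{2p-1-1/\nu}(\log n)^{O(1)}$ for a positive constant $\nu<(2p)!$, if $p\ge3$.
\end{enumerate}
\end{lemma}

\begin{construction}\label{con:code}
Let $S$ be the set of $L$-unique strings in $\ir_q(n)$. Obtain $S'$ and $\varphi$ from Theorem~\ref{thm:reduction} with $W=2p$ and $\cL=17$, and obtain $f$ from Lemma~\ref{lem:label}. Let $a$ be a most frequent value of $f\circ\varphi$ on $S'$, and define
\[
\cC_n=\{\bx\in S':f(\varphi(\bx))=a\}.
\]
\end{construction}

\subsection{The redundancy of the codes}

\begin{theorem}\label{thm:main}
For constants $q\ge4$ and $p\ge1$, the code $\cC_n$ corrects any number of duplications and at most $p$ edits. Its extra redundancy is at most $\rho_p(n)$, given in~\eqref{eq:main}.
\end{theorem}

\begin{IEEEproof}
Suppose distinct codewords $\bx$ and $\by$ can produce the same output $\bv$. Both are irreducible, so by Theorem~\ref{thm:root}, $R(\bv)$ can be obtained from each of them by at most $p$ $17$-substring edits. Substring edits are reversible, and hence $\bx$ and $\by$ are close. Then $\varphi(\bx)$ and $\varphi(\by)$ differ in $2p$ bursts, and $f(\varphi(\bx))\ne f(\varphi(\by))$, a contradiction.

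By Lemma~\ref{lem:unique} and Theorem~\ref{thm:reduction}, $\|S'\|\ge\|\ir_q(n)\|/(\log n)^{O(1)}$. Dividing by the number of values of $f$ gives the bound. For $p\ge3$, the logarithmic factors are absorbed because $\nu<(2p)!$.
\end{IEEEproof}

\subsection{Channels without duplications}

\begin{theorem}\label{thm:edits}
For constants $q\ge2$, $p\ge1$, and $\cL\ge1$, there are codes in $\Sigma_q^n$ that correct $p$ $\cL$-substring edits and have redundancy at most $\rho_p(n)$. In particular, the optimal redundancy for two deletions, and for two edits, is $(2+o(1))\log_q n$.
\end{theorem}

\begin{IEEEproof}
Apply Construction~\ref{con:code} with the given $\cL$ and with $S$ the set of all $L$-unique strings in $\Sigma_q^n$. Two strings that can produce the same output are close, so the proof of Theorem~\ref{thm:main} applies. The last statement follows from Levenshtein's lower bound $2\log_q n-O(1)$ for two deletions~\cite{levenshtein} (see~\cite[Section~1.2]{engad} for general $q$).
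\end{IEEEproof}

\section{Auxiliary labeling functions}\label{sec:aux}

This section proves the three parts of Lemma~\ref{lem:label}. Its notation is independent of Section~\ref{sec:reduction}.

\subsection{A greedy labeling function}

We begin with Varshamov's argument~\cite{varshamov}, applied to bursts. With $W=2$, it gives part~1 of Lemma~\ref{lem:label}.

\begin{lemma}\label{lem:greedy}
Let $G$ be an abelian group with $\|G\|>2Q^{4W}b^{W-1}$. There are elements $g(i,a)\in G$ such that $\bs\mapsto\sum_i g(i,s_i)$ is a $W$-burst labeling function on $[Q]^b$.
\end{lemma}

\begin{IEEEproof}
If $\bs$ and $\bs'$ differ in $W$ bursts, the difference of their labels is a nonzero linear form in the unknowns $g(i,a)$, with coefficients in $\{0,\pm1\}$. Choose the unknowns one at a time. Each form whose last unknown is $g(i,a)$ excludes one value for it. Such a form is specified by a burst containing $i$, by $W-1$ further bursts, and by the symbols of $\bs$ and $\bs'$ in these bursts. So at most $2b^{W-1}Q^{4W}$ values are excluded.
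\end{IEEEproof}

\subsection{Four bursts}

Let $\cA=[Q]\times\bbZ_5$. A \emph{type} is a nonzero vector in $\{0,\pm1\}^{\cA}$ with at most $10$ nonzero entries, and $\cT$ is the set of types. Functions on $\cA$ are extended linearly to $\bbZ^\cA$. A tuple $(e_1,\dots,e_k)$ of types is \emph{admissible} if $2\le k\le4$, its sum is zero, and, when $k=4$, no two of its members sum to zero. The next lemma is proved in Appendix~\ref{app:color}.

\begin{lemma}\label{lem:color}
There are an integer $\Gamma\le2^{O((\log n)^{3/4})}$, functions $\delta,\eta:\cA\to\{-\Gamma,\dots,\Gamma\}$, and a coloring $\chi:\{-4,\dots,n\}\to[\Gamma]$ with the following properties.
\begin{enumerate}
\item For $e,e'\in\cT$, we have $\delta(e)\ne0$, and $\delta(e')\eta(e)=\delta(e)\eta(e')$ only if $e'=\pm e$.
\item If $(e_1,\dots,e_k)$ is admissible, $u_1,\dots,u_k$ have the same color, and $\sum_j\delta(e_j)u_j=0$, then $u_1=\dots=u_k$.
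\end{enumerate}
\end{lemma}

For $\theta\in\bbZ_5$, partition the integers into \emph{$\theta$-cells} $\{u,\dots,u+4\}$ with $u\equiv\theta\pmod5$. The color of a cell is $\chi(u)$.

\begin{construction}\label{con:four}
For $\bs\in[Q]^n$, let $a_i=(s_i,i\bmod5)\in\cA$. Let $T=300\Gamma^2n$, and let $P$ be a prime with $201\Gamma^2T<P\le402\Gamma^2T$. Define
\[
F_1(\bs)=\sum_{i=1}^n\delta(a_i)\,i\bmod P,\qquad F_2(\bs)=\sum_{i=1}^n\big(\delta(a_i)\,i^2+T\eta(a_i)\,i\big)\bmod P.
\]
Identify $\cA\times[\Gamma]$ with a subset of a prime field of size $O(Q\Gamma)$ and characteristic greater than $8$. Let $\mathcal M_\theta(\bs)$ be the multiset of the $n$ pairs $(a_i,\text{color of the $\theta$-cell of }i)$. The label $f(\bs)$ consists of $F_1(\bs)$, $F_2(\bs)$, and the first eight power sums of $\mathcal M_\theta(\bs)$ for each $\theta\in\bbZ_5$.
\end{construction}

The function $f$ takes at most $P^2\cdot O(Q\Gamma)^{40}=n^2\,2^{O((\log n)^{3/4})}$ values. So the next lemma gives part~2 of Lemma~\ref{lem:label}.

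\begin{lemma}\label{lem:four}
The function $f$ of Construction~\ref{con:four} is a $4$-burst labeling function.
\end{lemma}

\begin{IEEEproof}
Suppose $\bs$ and $\bs'$ differ in four bursts and have the same label. A burst is divided between two $\theta$-cells for exactly one $\theta$. Fix a $\theta$ for which none of the four bursts is divided. Then $\bs$ and $\bs'$ differ in exactly $k$ cells, where $1\le k\le4$. Let $u_1,\dots,u_k$ be the first positions of these cells, which are distinct. Let $e_j\in\bbZ^\cA$ count the letters $a_i$ of $\bs$ in the $j$th of these cells, minus those of $\bs'$. The positions in a cell are distinct modulo $5$, so $e_j$ is a type.

The strings differ in at most eight positions. By Newton's identities, the equality of the power sums gives $\mathcal M_\theta(\bs)=\mathcal M_\theta(\bs')$. Therefore
\begin{equation}\label{eq:types}
\sum_{j:\chi(u_j)=c}e_j=0\qquad\text{for every color }c.
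\end{equation}

A letter $a\in\cA$ determines its offset $o(a)\in\{0,\dots,4\}$ in a $\theta$-cell. Let $\delta_1(a)=\delta(a)o(a)$. For every type $e$, we have $|\delta(e)|,|\eta(e)|\le10\Gamma$ and $|\delta_1(e)|\le40\Gamma$. Substitute $i=u_j+o(a_i)$ in $F_1$ and $F_2$. The terms that do not involve $u_j$ are linear in $e_j$, so they cancel by~\eqref{eq:types}. We obtain
\begin{align}
\sum_j\delta(e_j)u_j&=0,\label{eq:first}\\
\sum_j\Big(\delta(e_j)u_j^2+\big(2\delta_1(e_j)+T\eta(e_j)\big)u_j\Big)&\equiv0\pmod P.\label{eq:second}
\end{align}
Here~\eqref{eq:first} holds over the integers because its left side has absolute value less than $P$.

First suppose $(e_1,\dots,e_k)$ is admissible. By~\eqref{eq:types}, every color that appears does so at least twice. If two colors appeared, the tuple would consist of two pairs with zero sum. So the $u_j$ have the same color. By~\eqref{eq:first} and Lemma~\ref{lem:color} they are equal, a contradiction.

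Otherwise $k=4$, and we may assume $(e_1,e_2,e_3,e_4)=(e,-e,e',-e')$. By~\eqref{eq:first},
\begin{equation}\label{eq:chord}
\delta(e)(u_1-u_2)=-\delta(e')(u_3-u_4),
\end{equation}
and this integer is nonzero modulo $P$. Multiply~\eqref{eq:second} by $\delta(e)\delta(e')$ and divide by the integer in~\eqref{eq:chord}. This yields
\begin{equation}\label{eq:slope}
\delta(e)\delta(e')(u_1+u_2-u_3-u_4)+2\big(\delta(e')\delta_1(e)-\delta(e)\delta_1(e')\big)+T\big(\delta(e')\eta(e)-\delta(e)\eta(e')\big)\equiv0\pmod P.
\end{equation}
The first two terms together have absolute value at most $200\Gamma^2(n+12)<T$. The third has absolute value at most $200\Gamma^2T$. So~\eqref{eq:slope} holds over the integers, and the coefficient of $T$ is zero. By Lemma~\ref{lem:color}, $e'=\pm e$. Exchanging the last two cells if necessary, we may assume $e'=e$. Then~\eqref{eq:chord} gives $u_1-u_2=u_4-u_3$, and~\eqref{eq:slope} gives $u_1+u_2=u_3+u_4$. Hence $u_1=u_4$, a contradiction.
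\end{IEEEproof}

\subsection{More than four bursts}

Let $W=2p\ge6$. We use the following result, stated in terms of the columns of a parity-check matrix.

\begin{theorem}[{\cite[Theorem~5]{yd}}]\label{thm:yd}
Let $\mu>(W-2)!$ and $\kappa>W-2$ be primes. There are $\kappa^\mu$ vectors over $\bbF_\kappa$, of length $(W-2)\mu+\lceil\mu/(W-1)\rceil+1$, any $W$ of which are linearly independent.
\end{theorem}

Choose a prime $\mu$ with $(W-2)!<\mu\le2(W-2)!$, and let $\nu=\mu(W-1)+1$. Then $\nu<W!$. Let $b=\lceil n^{1/\nu}\rceil$, let $\kappa$ be a prime with $2Q^{4W}b^{W-1}<\kappa\le4Q^{4W}b^{W-1}$, and let $N=\kappa^\mu$. Since $Nb\ge b^\nu\ge n$, it suffices to label strings of length $Nb$.

The vectors in Theorem~\ref{thm:yd} have length at most $(W-1)\mu$. So we may regard them as elements $h_1,\dots,h_N$ of the first factor of
\[
G=\bbF_\kappa^{(W-1)\mu}\times\bbZ_{5Q^{4W}b^{W-2}}.
\]
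The size of this group is
\begin{equation}\label{eq:G}
\|G\|=5Q^{4W}N^{W-1}b^{W-2}\le b^{\nu(W-1)-1}(\log n)^{O(1)}\le n^{W-1-1/\nu}(\log n)^{O(1)}.
\end{equation}

\begin{construction}\label{con:many}
Divide the positions into $N$ groups of $b$ consecutive positions. The last position of a group is a \emph{boundary} position, and the others are \emph{interior}. Let $f_0:[Q]^{b-1}\to\bbF_\kappa$ be a $W$-burst labeling function from Lemma~\ref{lem:greedy}, and let $\bs^{(u)}$ be the interior part of the $u$th group of $\bs$. For elements $g(i,a)\in G$ to be chosen, define
\[
f(\bs)=\Big(\sum_{u=1}^N f_0(\bs^{(u)})h_u+\sum_{i\text{ boundary}}g(i,s_i),\ \sum_{i\text{ boundary}}s_i\bmod Q\Big).
\]
\end{construction}

In view of~\eqref{eq:G}, the next lemma gives part~3 of Lemma~\ref{lem:label}.

\begin{lemma}
The elements $g(i,a)$ can be chosen so that $f$ is a $W$-burst labeling function.
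\end{lemma}

\begin{IEEEproof}
Let $\bs$ and $\bs'$ differ in $W$ bursts. Suppose first that they agree at all boundary positions. A burst contains interior positions of only one group, so between $1$ and $W$ groups differ. The value of $f_0$ changes in each of them. The first components of the labels then differ, by the independence of the $h_u$. If $\bs$ and $\bs'$ differ at exactly one boundary position, the second components differ.

In the remaining case they differ at two or more boundary positions. Since $f_0$ is a sum over positions, the difference of the first components depends only on the positions where the strings differ and on their symbols there. It is a constant plus a nonzero linear form in the $g(i,a)$ with coefficients in $\{0,\pm1\}$. As in Lemma~\ref{lem:greedy}, choose these unknowns one at a time and count the expressions whose last unknown is $g(i,a)$. One burst contains $i$, for which there are $2$ choices. A different burst contains another boundary position, for which there are at most $2N$ choices. Each of the other $W-2$ bursts has at most $Nb$ choices, and the symbols have at most $Q^{4W}$. So at most $4Q^{4W}N^{W-1}b^{W-2}<\|G\|$ values are excluded.
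\end{IEEEproof}

\section{A lower bound on the redundancy}\label{sec:lower}

A packing argument inside $\ir_q(n)$ does not suffice, because a code may contain many strings with the same root. The next lemma limits their number. It is proved in Appendix~\ref{app:roots}, using a description of descendants similar to those in~\cite{chee,kovacevic} and the probabilistic proof of Tuza's set-pair inequality~\cite{tuza}.

\begin{lemma}\label{lem:roots}
Let $\br$ be irreducible, and let $U$ be a set of descendants of $\br$, no two of which have a common descendant. Then $\sum_{\bx\in U}(2/3)^{|\bx|-|\br|}\le1$.
\end{lemma}

\begin{corollary}\label{cor:dup}
Let $q\ge4$, and let $U$ be a set of strings of length at most $N$, no two of which have a common descendant. For every integer $k\ge0$, at most $4(3/4)^k\|\ir_q(N)\|$ strings in $U$ have a root of length at most $N-k$. In particular, $\|U\|\le4\|\ir_q(N)\|$.
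\end{corollary}

\begin{IEEEproof}
By Lemma~\ref{lem:unique}, there are at most $2^{-j}\|\ir_q(N)\|$ roots of length $N-j$. By Lemma~\ref{lem:roots}, each is the root of at most $(3/2)^j$ strings in $U$. Now sum over $j\ge k$.
\end{IEEEproof}

Thus, for duplications only, $\ir_q(n)$ is optimal within a factor of $4$, where~\cite{kovacevic} gives a subexponential factor. We next show that edits can produce many different roots.

\begin{lemma}\label{lem:insert}
Let $q\ge4$, and consider a window of $20$ consecutive symbols of an irreducible string $\br$. Using at most one duplication and one edit inside the window, one can insert a string $\bz$ with $1\le|\bz|\le3$ after one of its $7$th to $12$th symbols, such that the result is irreducible and $z_1$ differs from the symbol that follows $\bz$.
\end{lemma}

\begin{IEEEproof}
Since $\br$ is irreducible, three distinct symbols $abc$ start at position $5$ or $6$ of the window. Let $e$ be the next symbol. If there is a symbol $d\notin\{a,b,c,e\}$, duplicate $abc$ and substitute $d$ for the second $a$. This turns $abce$ into $abc\,\underline{dbc}\,e$. No repeat contains the new $d$, since it differs from the three symbols on each side. The part before it is a prefix of $\br$ and the part after it is a suffix of $\br$, so the result is irreducible.

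Otherwise $q=4$ and $a,b,c,e$ are distinct, and we try again one position to the right. If five successive attempts fail, the window contains $abce\,abce$, and we insert $c$ to obtain $abce\,\underline{c}\,abce$. A repeat containing the new symbol would pair it with the $c$ two positions to its left or the $c$ three positions to its right. It would then be $bcec$, $ceca$, $cecabc$, or $ecabce$, or would begin with $cabce$. None of these is possible.
\end{IEEEproof}

\begin{theorem}\label{thm:lower}
For constants $q\ge4$ and $p\ge1$, every code $\cC\subseteq\Sigma_q^n$ that corrects duplications and $p$ edits has extra redundancy at least $p\log_q n-O(1)$.
\end{theorem}

\begin{IEEEproof}
Let $\cC'$ be the set of codewords whose roots have length at least $0.99n$. By Corollary~\ref{cor:dup}, $\|\cC\setminus\cC'\|\le2^{-\Omega(n)}\|\ir_q(n)\|$.

Let $\bx\in\cC'$, and fix a sequence of duplications that produces $\bx$ from its root $\br$. Their lengths sum to at most $n/100$, so at most $n/100$ symbols of $\br$ are ever copied. Hence $\br$ has at least $n/30$ disjoint windows of length $20$ in which no symbol is copied. These windows appear intact in $\bx$. Fix an insertion from Lemma~\ref{lem:insert} in each of them.

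Making the insertions in any $p$ of the windows turns $\br$ into an irreducible string $\br'$, as the insertion points are too far apart for a repeat to involve two of them. Different sets of windows give different strings $\br'$. Indeed, in the first window that belongs to only one of the sets, the two strings differ at the position of $z_1$. Making the same insertions in $\bx$ gives a descendant of $\br'$ of length at most $n+3p$.

In this way each $\bx\in\cC'$ produces $\Omega(n^p)$ channel outputs. Two outputs of the same codeword have no common descendant, because their roots differ. Neither do outputs of different codewords, because $\cC$ corrects duplications and $p$ edits. By Corollary~\ref{cor:dup} and Lemma~\ref{lem:unique},
\[
\|\cC'\|\cdot\Omega(n^p)\le4\|\ir_q(n+3p)\|\le4q^{3p}\|\ir_q(n)\|.
\]
Therefore $\|\cC\|=O(\|\ir_q(n)\|/n^p)$.
\end{IEEEproof}

\section{Conclusion}\label{sec:conclusion}

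We showed that correcting $p$ edits in addition to short duplications costs $(p+o(1))\log_q n$ symbols when $p\le2$, and that for $p\ge3$ the coefficient is at least $p$ and strictly less than $2p-1$. The main tool converts edits into bursts of substitutions at a cost of $O(\log\log n)$ symbols. It also applies without duplications, where it determines the leading term of the optimal redundancy for two deletions.

Two problems remain open. The first is the coefficient for $p\ge3$. By Theorem~\ref{thm:reduction}, a $2p$-burst labeling function with $n^{p+o(1)}$ values would match the lower bound. However, it would also give codes of Hamming distance $2p+1$ with coefficient $p$ over every fixed alphabet, whereas the best coefficient we know of for large alphabets is $2p-2$~\cite{yekhanin}. Reaching $2p-2$ for bursts is a natural intermediate goal. The second problem is efficient encoding and decoding. The obstacle is Lemma~\ref{lem:common}, which compares exponentially many references.

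\begin{thebibliography}{99}

\bibitem{yazdi} S.~H.~T. Yazdi, H.~M. Kiah, E.~Garcia-Ruiz, J.~Ma, H.~Zhao, and O.~Milenkovic, ``DNA-based storage: Trends and methods,'' \emph{IEEE Trans. Mol. Biol. Multi-Scale Commun.}, vol.~1, no.~3, pp.~230--248, 2015.

\bibitem{jain} S.~Jain, F.~Farnoud, M.~Schwartz, and J.~Bruck, ``Duplication-correcting codes for data storage in the DNA of living organisms,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, no.~8, pp.~4996--5010, 2017.

\bibitem{kovacevic} M.~Kova\v{c}evi\'c, ``On the maximum number of non-confusable strings evolving under short tandem duplications,'' arXiv:1911.06561.

\bibitem{tf} Y.~Tang and F.~Farnoud, ``Error-correcting codes for short tandem duplication and edit errors,'' \emph{IEEE Trans. Inf. Theory}, vol.~68, no.~2, pp.~871--880, 2022.

\bibitem{twlgf} Y.~Tang, S.~Wang, H.~Lou, R.~Gabrys, and F.~Farnoud, ``Low-redundancy codes for correcting multiple short-duplication and edit errors,'' arXiv:2208.02330, 2022.

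\bibitem{levenshtein} V.~I. Levenshtein, ``Binary codes capable of correcting deletions, insertions, and reversals,'' \emph{Soviet Physics Doklady}, vol.~10, no.~8, pp.~707--710, 1966.

\bibitem{bui} Q.~D. Bui, S.~Wang, M.~Hagiwara, and V.~K. Vu, ``Seed recycling: Explicit codes for mixed synchronization errors matching the leading term of the Gilbert--Varshamov bound,'' arXiv:2610.15631, 2026.

\bibitem{gsy} R.~Gabrys, S.~Singhvi, and E.~Yaakobi, ``Making every edit count: Efficient binary edit correction at the Gilbert--Varshamov bound,'' arXiv:2611.04023, 2026.

\bibitem{xie} H.~Xie and Z.~Chen, ``Explicit edit codes via multicoloring,'' arXiv:2611.16835, 2026.

\bibitem{engad} E.~En Gad, ``Polynomially larger deletion codes by linear hashing of substring counts,'' arXiv:2609.19493, 2026.

\bibitem{li} Y.~Li, Y.~Tang, H.~Lou, R.~Gabrys, and F.~Farnoud, ``Asymptotically optimal codes correcting one substring edit,'' arXiv:2507.13808, 2025.

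\bibitem{yd} S.~Yekhanin and I.~Dumer, ``Long nonbinary codes exceeding the Gilbert--Varshamov bound for any fixed distance,'' arXiv:cs/0406039, 2004.

\bibitem{yekhanin} S.~Yekhanin, ``Nonlinear fixed-distance codes via real lifts of moment configurations,'' arXiv:2610.19960, 2026.

\bibitem{hs} B.~Haeupler and A.~Shahrasbi, ``Synchronization strings: Codes for insertions and deletions approaching the Singleton bound,'' arXiv:1704.00807, 2017.

\bibitem{mpx} G.~L. Miller, R.~Peng, and S.~C. Xu, ``Parallel graph decompositions using random shifts,'' in \emph{Proc. ACM SPAA}, 2013.

\bibitem{mt} F.~McSherry and K.~Talwar, ``Mechanism design via differential privacy,'' in \emph{Proc. IEEE FOCS}, 2007.

\bibitem{behrend} F.~A. Behrend, ``On sets of integers which contain no three terms in arithmetical progression,'' \emph{Proc. Nat. Acad. Sci. USA}, vol.~32, pp.~331--332, 1946.

\bibitem{ruzsa} I.~Z. Ruzsa, ``Solving a linear equation in a set of integers I,'' \emph{Acta Arith.}, vol.~65, pp.~259--282, 1993.

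\bibitem{varshamov} R.~R. Varshamov, ``Estimate of the number of signals in error correcting codes,'' \emph{Dokl. Akad. Nauk SSSR}, vol.~117, pp.~739--741, 1957.

\bibitem{chee} Y.~M. Chee, J.~Chrisnata, H.~M. Kiah, and T.~T. Nguyen, ``Deciding the confusability of words under tandem repeats in linear time,'' \emph{ACM Trans. Algorithms}, vol.~15, no.~3, 2019.

\bibitem{tuza} Z.~Tuza, ``Inequalities for two set systems with prescribed intersections,'' \emph{Graphs Combin.}, vol.~3, pp.~75--80, 1987.

\end{thebibliography}

\appendices

\section{Proof of Lemma~\ref{lem:unique}}\label{app:unique}

Let $A_j=\|\ir_q(j)\|$. Clearly $A_{j+1}\le qA_j$. Appending a symbol to $\br\in\ir_q(j)$ creates a repeat only if the symbol is $r_j$, or is $r_{j-2}$, or is $r_{j-1}$ with $r_{j-2}=r_j$. At most two symbols are excluded, so $A_{j+1}\ge(q-2)A_j\ge2A_j$.

The sequence $A_j$ is submultiplicative, so $A_j\ge\lambda^j$ for $\lambda=\lim_j A_j^{1/j}\ge2$. It also counts walks in a fixed finite graph, whose vertices are the irreducible strings of length $5$. Hence $A_j\le(j+2)^{O(1)}\lambda^j$.

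Suppose the same string of length $L$ starts at positions $i<j$ of $\bx\in\ir_q(n)$. Then $\bx$ is determined by $i$, $j$, its first $j-1$ symbols, and its last $n-j-L+1$ symbols, even if the two occurrences overlap. So the number of such $\bx$ is at most $n^{O(1)}\lambda^{n-L}=o(A_n)$. In $\Sigma_q^n$, the same count gives at most $n^2q^{n-L}=o(q^n)$ strings.

\section{Proof of Lemma~\ref{lem:color}}\label{app:color}

\emph{Signs.} We first show that for each admissible tuple, some real linear functional is negative on exactly one $e_j$ and positive on the others. Since the $e_j$ sum to zero, a functional that vanishes on none of them takes both signs. For $k\le3$, either it or its negative is as required.

Let $k=4$. Parallel types are equal up to sign, so every $e_j$ parallel to $e_1$ equals $e_1$. Take a functional that vanishes on $e_1$ and on no $e_j\ne e_1$. Perturb it slightly in two ways, making it positive and negative on $e_1$, respectively. The two perturbations have different numbers of positive values, so one of these numbers is $1$ or $3$. That perturbation or its negative is as required.

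\emph{Polynomial coefficients.} An admissible tuple involves at most $40$ coordinates, and up to renaming the coordinates there are finitely many tuples. So there is an absolute constant $C$ such that each tuple has a functional as above with integer coefficients in $[-C,C]$. A uniformly random function $\cA\to\{-C,\dots,C\}$ therefore works for a given tuple with probability at least $(2C+1)^{-40}$. There are $(\log n)^{O(1)}$ tuples. By a union bound, there are $\Delta=O(\log\log n)$ such functions $\psi_1,\dots,\psi_\Delta$, one of which works for each tuple.

By Lagrange interpolation, for each $a\in\cA$ there is $\delta_a(w)\in\bbZ[w]$ of degree less than $\Delta$ with $\delta_a(t)=(\Delta-1)!\,\psi_t(a)$ for $t\in[\Delta]$. For a type $e$, let $\delta_e(w)=\sum_a e(a)\delta_a(w)$. The absolute values of its coefficients sum to at most an integer $H\le2^{O(\Delta\log(\Delta+1))}$. It is not the zero polynomial, since $(e,-e)$ is admissible. Set
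\[
r=\lceil(\log n)^{1/3}\rceil,\qquad B=2^r,\qquad M=5HB,\qquad \delta(a)=\delta_a(M).
\]
Then $|\delta(a)|\le HM^\Delta$. A nonzero integer polynomial whose coefficients have absolute value less than $M$ does not vanish at $M$. Hence $\delta(e)=\delta_e(M)\ne0$ for every type $e$.

\emph{Property 1.} If $e'\ne\pm e$, then $\delta(e')e-\delta(e)e'$ is a nonzero vector. A uniformly random $\eta:\cA\to[\|\cT\|^2+1]$ vanishes on it with probability at most $1/(\|\cT\|^2+1)$. So some $\eta$ vanishes on none of these vectors.

\emph{The coloring.} Since $M^{r(r+\Delta)}>n+4$, each $u\in\{-4,\dots,n\}$ has an expansion
\[
u+4=\sum_{x=0}^{r-1}\sum_{y=0}^{r+\Delta-1}u_{x,y}M^{x(r+\Delta)+y},\qquad 0\le u_{x,y}<M.
\]
Let $v_{u,x}(w)=\sum_{y<r}(u_{x,y}\bmod B)w^y$. The color of $u$ consists of the digits $u_{x,y}$ with $y\ge r$, the quotients $\lfloor u_{x,y}/B\rfloor$ with $y<r$, and the polynomial $\sum_x v_{u,x}(w)^2$. The number of colors is at most
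\[
M^{r\Delta}(5H)^{r^2}(r^2B^2)^{2r}\le2^{O(r^2\Delta\log(\Delta+1))}\le2^{O((\log n)^{3/4})}.
\]
Let $\Gamma$ be the maximum of the number of colors and all $|\delta(a)|$ and $|\eta(a)|$.

\emph{Property 2.} Let $e_j$ and $u_j$ be as in the statement. As the $u_j$ have the same color, $u_j-\sum_x v_{u_j,x}(M)M^{x(r+\Delta)}$ does not depend on $j$. Also $\sum_j\delta(e_j)=0$. Therefore
\[
\sum_{x=0}^{r-1}M^{x(r+\Delta)}P_x(M)=0,\qquad\text{where }P_x(w)=\sum_j\delta_{e_j}(w)\,v_{u_j,x}(w).
\]
Each $P_x$ has degree less than $r+\Delta$ and coefficients of absolute value at most $4HB<M$. It follows that every $P_x$ is the zero polynomial.

Choose $t$ such that $\psi_t$ works for $(e_1,\dots,e_k)$. For all real $w$ near $t$, one of the numbers $\delta_{e_j}(w)$ is negative, the others are positive, and their sum is zero. The equations $P_x(w)=0$ then say that one of the points $(v_{u_j,0}(w),\dots,v_{u_j,r-1}(w))\in\mathbb R^r$ is a convex combination of the others, with positive weights. These points have the same Euclidean length, because the $u_j$ have the same color. By strict convexity they coincide. This holds for infinitely many $w$, so the polynomials $v_{u_j,x}$ do not depend on $j$. Hence $u_1=\dots=u_k$.

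\section{Proof of Lemma~\ref{lem:roots}}\label{app:roots}

If $|\br|\le1$, then $\|U\|\le1$, so assume $|\br|\ge2$. For a string $\bs=s_1\cdots s_M$ in which adjacent symbols differ, let $\cW(\bs)$ be the set of strings
\[
s_1\bw_1s_2\bw_2\cdots\bw_{M-1}s_M,\qquad \bw_i\in\{s_i,s_{i+1}\}^*.
\]
We call $s_i\bw_is_{i+1}$ a \emph{piece}. We need three facts.

\begin{enumerate}
\item Any two strings in $\cW(\bs)$ have a common descendant. Indeed, duplications of lengths $1$ and $2$ turn each piece into $(s_i^Ks_{i+1}^K)^K$ for any large $K$.
\item The set $\cW(\bs)$ is closed under duplicating a substring with at most two distinct symbols. For lengths $1$ and $2$, the substring lies in a piece. For length $3$, the duplication is a composition of shorter ones, as in $aba\to ababa\to abaaba$ and $aab\to aabab\to aabaab$.
\item In a string of $\cW(\bs)$, three consecutive distinct symbols do not lie in one piece. So they are centered at some $s_i$ and spell $s_{i-1}s_is_{i+1}$. Duplicating them gives a string in $\cW(\bs')$, where $\bs'$ results from duplicating $s_{i-1}s_is_{i+1}$ in $\bs$.
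\end{enumerate}

Let $J=\{j\in[|\br|-2]:r_j\ne r_{j+2}\}$. For $c\in\bbZ_{\ge0}^J$, obtain $\br^c$ from $\br$ by inserting $(r_{j+2}r_jr_{j+1})^{c_j}$ immediately after $r_{j+1}$, for each $j\in J$. Any three consecutive distinct symbols of $\br^c$ lie in one of the resulting substrings $(r_jr_{j+1}r_{j+2})^{c_j+1}$, and duplicating them increases $c_j$ by one. By facts~2 and~3, every descendant $\bx$ of $\br$ lies in $\cW(\br^c)$ for some $c$.

Fix such a $c$ and such a representation for each $\bx\in U$. For $j\in J$, the original symbol $r_{j+1}$ has neighbors $r_j$ and $r_{j+2}$ in $\br^c$. Call $j$ \emph{blocked} if these are not its neighbors in $\bx$. In that case an adjacent string $\bw_i$ has a copy of $r_{j+1}$ next to it. Since adjacent symbols of $\br^c$ differ, no such copy serves two indices. So if $\beta$ indices are blocked,
\begin{equation}\label{eq:excess}
|\bx|-|\br|\ge3\sum_jc_j+\beta.
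\end{equation}

If $j$ is not blocked, we can duplicate $r_jr_{j+1}r_{j+2}$ in $\bx$. This increases $c_j$ by one and leaves the set of blocked indices unchanged. Thus $\bx$ has a descendant in $\cW(\br^{c'})$ for every $c'$ in
\[
V(\bx)=\{c':c'_j\ge c_j\text{ for all }j,\text{ with equality for blocked }j\}.
\]
By fact~1, the sets $V(\bx)$, $\bx\in U$, are disjoint. Choose the $c'_j$ independently at random with $\Pr[c'_j\ge i]=(8/27)^i$ for $i\ge0$. By~\eqref{eq:excess},
\[
\Pr[c'\in V(\bx)]=(8/27)^{\sum_jc_j}(19/27)^\beta\ge(2/3)^{|\bx|-|\br|}.
\]
Summing over $\bx\in U$ completes the proof.

\end{document}
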